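\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\renewcommand{\d}{\delta}
\newcommand{\e}{\varepsilon}
\renewcommand{\o}{\omega}
\newcommand{\ps}{\emptyset}
\newcommand{\rest}{\upharpoonright}
\newcommand{\sst}{\subseteq}
\newcommand{\cu}{\mathcal U}
\newcommand{\cs}{\mathcal S}
\newcommand{\ca}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\FCA}{\mathrm{FCA}}
\newcommand{\seq}[1]{\left<#1\right>}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
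\newcommand{\dist}{\operatorname{dist}}

\title{Uncountably tight dual balls from matrices of sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Banach spaces from matrices of finite subsets of $\o_1$, and derive their covering properties from strong forms of unboundedness of the matrix.
Assuming $\diamondsuit$, we obtain a weakly Lindel\"of Banach space whose dual ball is not countably tight.
Hence $C_p(X)$ can contain a compact set of uncountable tightness for a Lindel\"of space $X$.
We also obtain a compact space $K$ such that $C(K)$ has Corson's property (C) and $P(K)$ is not countably tight.
Together with known consequences of forcing axioms, this shows that a problem of Arhangel'skii and a problem of Pol are independent of ZFC.
\end{abstract}

\maketitle

\section{Introduction}

In this note we build Banach spaces from matrices of sets, and use them to settle two old problems about countable tightness.
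Both problems ask whether a covering property of a space forces a compact set of functions on that space to be countably tight.
Terminology is collected in Section \ref{s:prelim}.
Our starting point is the work of Kuzeljevi\'c, Milo\v sevi\'c, and Todor\v cevi\'c \cite{KMT}, who attach a topological group to every matrix of subsets of $\o_1$.
Coherence of the matrix makes the countable initial parts of their group metrizable.
Its unboundedness, a statement about two members of an uncountable family of disjoint finite sets, then makes the whole group Fr\'echet.
We divide the work in the same way.
Here the matrix tells us how to glue separable pieces of a Banach space, and unboundedness, suitably strengthened, gives the covering property.

The first problem comes from $C_p$-theory.
By the Arhangel'skii--Pytkeev theorem, $C_p(X)$ is countably tight iff all finite powers of $X$ are Lindel\"of.
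Arhangel'skii asked whether every \emph{compact} subspace of $C_p(X)$ is countably tight when only $X$ is assumed to be Lindel\"of, see \cite{Ar90,Ar92}.
He proved in \cite{Ar92} that PFA gives a positive answer.
Tall \cite{Ta} showed that several related consequences of forcing axioms are not theorems of ZFC, but we know of no earlier example with uncountable tightness.
We find one among dual balls of Banach spaces.
The principle $\FCA$ below is recalled in Section \ref{s:prelim}, and it follows from $\diamondsuit$.

\begin{theorem}\label{t:A}
Assume $\FCA$, or that the universe is an extension by one Cohen real.
Then for every $n\ge1$ there is a Banach space $E$ such that $E^n$ is weakly Lindel\"of and $B_{E^*}$ is not countably tight.
In particular, there is a space $X$ such that $X^n$ is Lindel\"of and $C_p(X)$ has a compact subspace of uncountable tightness.
\end{theorem}

The second problem concerns property (C), the convex version of the Lindel\"of property introduced by Corson \cite{Co}.
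Pol \cite{Po80} proved that $E$ has (C) iff every point in the weak$^*$ closure of a bounded set $A\sst E^*$ lies in the weak$^*$ closed convex hull of a countable subset of $A$.
It has been open whether this implies that $B_{E^*}$ is countably tight.
Mart\'inez-Cervantes and Poveda \cite{MP} proved that it does under PFA, and Theorem \ref{t:A} is a consistent counterexample.
The most studied case is Pol's problem from \cite{Po82}: if $C(K)$ has (C), is $P(K)$ countably tight?
Frankiewicz, Plebanek, and Ryll-Nardzewski \cite{FPR} gave a positive answer under $\mathrm{MA}+\neg\mathrm{CH}$, and Plebanek and Sobota \cite{PS} gave one in ZFC for spaces of the form $K\times K$.
The closest example we know is that of Koszmider and Silber \cite{KS}, who used $\diamondsuit$ to show that (C) does not exclude nonseparable measures on $K$.
In their example $P(K)$ is countably tight.

\begin{theorem}\label{t:B}
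Assume $\FCA$.
Then there is a compact space $K\sst[-1,1]^{\o_1}$ such that $C(K)$ has property (C) and $P(K)$ is not countably tight.
\end{theorem}

So Pol's problem is independent of ZFC, and the same holds for Arhangel'skii's problem provided that PFA is consistent.

Several ideas come from elsewhere.
Twisted perfect preimages of $\o_1$, as in Fremlin's paper \cite{Fr}, are the topological model for the spaces in Section \ref{s:lindelof}.
Composing a characteristic of walks with a Cohen real is a method of Todor\v cevi\'c \cite{To07}.
Averaging over amalgamated copies of a finite structure is used in \cite{LT,To17}, and the contraction of measures by projective maps goes back to Furstenberg \cite{Fu}.

\subsection{The outline of the paper}
In Section \ref{s:matrices} we turn a matrix into a coherent function with values in a countable group, and we isolate the form of unboundedness that we need.
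In Section \ref{s:lindelof} such a function is combined with an action of the group to produce a Banach space, and we characterize when this space is weakly Lindel\"of.
Section \ref{s:spheres} applies this to odd functions on spheres and proves Theorem \ref{t:A}.
Theorem \ref{t:B} is proved in Section \ref{s:measures}, which does not depend on Sections \ref{s:lindelof} and \ref{s:spheres}.

\section{Preliminaries}\label{s:prelim}

For sets of ordinals, $a<b$ means that all members of $a$ are below all members of $b$.
The increasing enumeration of a finite set $a$ is $a(0),a(1),\dots$.
Topological spaces are Tychonoff.
A space is \emph{countably tight} if each point in the closure of a set is in the closure of a countable subset of it.
The space of continuous real functions on $X$ with the pointwise topology is $C_p(X)$.

Banach spaces are real, and are called \emph{weakly Lindel\"of} if their weak topology is Lindel\"of.
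The dual ball $B_{E^*}$, and the set $P(K)$ of Radon probability measures on a compact space $K$, always carry the weak$^*$ topology.
A Banach space has \emph{property (C)} if a family of closed convex sets has non-empty intersection whenever all its countable subfamilies do.
The next criterion is a variant of an argument from \cite{Po80}.

\begin{lemma}\label{l:C}
Let $E$ be a Banach space of density at most $\aleph_1$.
Suppose that for each sequence $\seq{x_\xi:\xi<\o_1}$ in $E$ and each $\e>0$ there are non-empty finite sets $a<b$ with
$$\Bigl\lVert\frac1{\abs a}\sum_{\xi\in a}x_\xi-\frac1{\abs b}\sum_{\xi\in b}x_\xi\Bigr\rVert<\e.$$
Then $E$ has property (C).
\end{lemma}
\begin{proof}
Any family of closed subsets of $E$ has a subfamily of size at most $\aleph_1$ with the same intersection.
So it suffices to show that a decreasing sequence $\seq{C_\a:\a<\o_1}$ of non-empty closed convex sets has non-empty intersection.

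We claim that for each $\e>0$ there is $z\in E$ with $\dist(z,C_\a)\le\e$ for all $\a$.
Suppose not.
Then we can recursively choose increasing ordinals $\a_\xi$ and points $x_\xi\in C_{\a_\xi}$ so that each of the countably many averages over finite sets $a\sst\xi$ is at distance more than $\e$ from $C_{\a_\xi}$.
The average over a finite set $b$ belongs to $C_{\a_{\min b}}$, so this contradicts the hypothesis.

Apply the claim successively with $\e=2^{-j}$ to get points $z_j$.
After step $j$, intersect all the sets with the closed ball of radius $2^{1-j}$ around $z_j$, which leaves them non-empty.
The sequence $\seq{z_j:j<\o}$ is Cauchy, and its limit belongs to every $C_\a$.
\end{proof}

We now recall the construction schemes of Todor\v cevi\'c \cite{To17}.
Fix a sequence $\seq{r_k:k\ge1}$, with $r_k<k$, in which every natural number appears infinitely often.
By a \emph{type} we mean a sequence of integers $n_k>k$ for $k\ge1$.
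It determines numbers
$$m_0=1,\qquad d_k=m_{k-1}-r_k,\qquad m_k=r_k+n_kd_k.$$
By induction, $m_{k-1}\ge k$, $d_k\ge1$, and $m_k>m_{k-1}$.
Let $S$ be a set of $m_k$ ordinals, where $k\ge1$.
Its first $r_k$ elements form its \emph{root}, and the rest splits into $n_k$ consecutive \emph{blocks} of size $d_k$.
For $i<n_k$, the \emph{piece} $S_i$ is the union of the root and the $i$th block.
Thus $\abs{S_i}=m_{k-1}$.

A \emph{scheme} of the given type is a family $\cs=\bigcup_{k<\o}\cs_k$, where $\cs_k\sst[\o_1]^{m_k}$, such that:
\begin{itemize}
\item[(S1)] every finite subset of $\o_1$ is contained in a member of $\cs$,
\item[(S2)] if $S,T\in\cs_k$, then $S\cap T$ is an initial segment of both $S$ and $T$,
\item[(S3)] if $k\ge1$ and $S\in\cs_k$, then all pieces of $S$ are in $\cs_{k-1}$.
\end{itemize}
A set $S\in\cs_k$ \emph{captures} distinct sets $a_0,\dots,a_{n_k-1}$ if $a_0\sst S_0$ and, for each $i<n_k$, the increasing bijection from $S_0$ onto $S_i$ maps $a_0$ onto $a_i$.
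The scheme is \emph{fully capturing} if for every uncountable $\ca\sst[\o_1]^{<\o}$ there are arbitrarily large $k$ such that some $S\in\cs_k$ captures $n_k$ members of $\ca$.
We write $\FCA$ for the statement that there is a fully capturing scheme of every type.
It follows from $\diamondsuit$ (see \cite{To17,CGT}), and it holds after adding $\aleph_1$ Cohen reals (see \cite{KL}).
Each of our examples uses a single type.
So the following known fact is enough for the consistency results, and we include its short proof.

\begin{lemma}\label{l:forcing}
For each type there is a ccc poset adding a fully capturing scheme of that type.
\end{lemma}
\begin{proof}
Conditions are subsets of $\o_1$ whose size is some $m_k$.
A condition $S$ extends $T$ if $T$ is obtained from $S$ by passing to a piece finitely many times.
Since $S_0$ is an initial segment of $S$, a condition extends all conditions which are its initial segments.

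If $S$ extends conditions $T$ and $T'$ of equal size, then $T\cap T'$ is an initial segment of both.
This follows by induction on $\abs S$.
Indeed, suppose that $T$ and $T'$ come from different pieces $S_i$ and $S_{i'}$, let $T''$ be the copy of $T'$ in $S_i$, and let $R$ be the root of $S$.
Then $T\cap T'=T\cap T''\cap R$ is an initial segment of $T$, and the situation is symmetric.
Hence the generic filter satisfies (S1)--(S3) on its union, which is an unbounded subset of $\o_1$.

Suppose that $T_\xi$ are conditions and $a_\xi\sst T_\xi$ are distinct sets, for $\xi<\o_1$.
Thinning out, assume that the $T_\xi$ have size $m_j$, that they form a $\Delta$-system whose root $R$ is an initial segment of each, and that $a_\xi$ occupies the same positions in $T_\xi$ for all $\xi$.
Take any $k>j$ with $r_k=\abs R$, and end-extend each $T_\xi$ to a set of size $m_{k-1}$.
Choose $n_k$ of these sets whose parts above $R$ lie one after another.
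Their union extends the corresponding conditions $T_\xi$ and captures the corresponding sets $a_\xi$.
Taking $a_\xi=T_\xi$, we see that the poset is ccc.
Taking conditions $T_\xi$, below a given one, which force $a_\xi$ into a given uncountable family, we see that the generic filter is fully capturing.
Finally, identify its union with $\o_1$ by the increasing bijection.
\end{proof}

\section{Matrices}\label{s:matrices}

By a \emph{finite matrix} we mean a family $\F=\set{F_k(\b):k<\o,\ \b<\o_1}$ of finite sets such that:
\begin{itemize}
\item[(M1)] $F_0(\b)=\ps$, $F_k(\b)\sst F_{k+1}(\b)$, and $\bigcup_{k<\o}F_k(\b)=\b$,
\item[(M2)] if $\a\in F_k(\b)$, then $F_k(\b)\cap\a=F_k(\a)$.
\end{itemize}
These are strong $\o$-matrices in the sense of \cite{KMT}.
As in that paper, we put $\rho_\F(\a,\b)=\min\set{k:\a\in F_k(\b)}$ for $\a<\b$, and we let $\rho_\F(\b,\b)=0$.
Finite matrices exist in ZFC: take $F_k(\b)=\set{\a<\b:\rho(\a,\b)<k}$ for the subadditive function $\rho$ of \cite{To07}, see also \cite[Section 5]{KMT}.
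Schemes give further examples.

\begin{lemma}\label{l:schemematrix}
Let $\cs$ be a scheme.
Setting $F_k(\b)=S\cap\b$, for any $S\in\cs_k$ containing $\b$, defines a finite matrix.
Moreover, if $T\subsetneq S$ are in $\cs$, then $T$ is contained in a piece of $S$.
\end{lemma}
\begin{proof}
By (S1) and (S3), each $\b$ belongs to a member of each $\cs_k$.
By (S2), the definition does not depend on that member.
Now (M1) follows from (S1) and (S3), and (M2) is immediate.
For the last statement let $T\in\cs_j$ and $S\in\cs_k$, so that $j<k$.
If $\b=\max T$ belongs to $S_i$, then $T\cap\b=F_j(\b)\sst F_{k-1}(\b)\sst S_i$.
\end{proof}

Let $\Gamma$ be a countably infinite group, and let $g$ assign an element $g(\a,\b)\in\Gamma$ to all $\a\le\b<\o_1$, with $g(\b,\b)=1$.
We call $g$ \emph{coherent} if for every limit ordinal $\d$ and every $\b\ge\d$ there is $\g<\d$ such that
$$g(\xi,\b)=g(\xi,\d)\,g(\d,\b)\quad\mbox{whenever }\g<\xi\le\d.$$
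We call $g$ \emph{full} if for every uncountable family $\ca$ of pairwise disjoint subsets of $\o_1$ of a fixed finite size $l$, and all $v_0,\dots,v_{l-1}\in\Gamma$, there are $a<b$ in $\ca$ such that
$$g(a(i),\min b)=v_i\quad\mbox{for all }i<l.$$
Thus fullness asks for prescribed values where the unboundedness of \cite{KMT} asks for large ones.

Given a finite matrix $\F$ and $h:\o\times\o\to\Gamma$, we define $g=g_{\F,h}$ by recursion on $\rho_\F$.
Let $\a<\b$ and $k=\rho_\F(\a,\b)$.
Let $\a'$ be the least element of $F_{k-1}(\b)\cup\set\b$ above $\a$.
Then $\rho_\F(\a',\b)<k$, and we set
\begin{equation}\label{eq:g}
g(\a,\b)=h\bigl(k,\abs{F_k(\a)}\bigr)\,g(\a',\b).
\end{equation}

\begin{lemma}\label{l:coherent}
The function $g_{\F,h}$ is coherent.
\end{lemma}
\begin{proof}
Let $\d<\b$, where $\d$ is a limit ordinal, and let $k=\rho_\F(\d,\b)$.
Take $\g<\d$ above all members of $F_k(\d)$.
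For $j\ge k$ we have $\d\in F_j(\b)$, so $F_j(\b)\cap\d=F_j(\d)$.
We prove the required equality for $\xi\in(\g,\d]$ by induction on $l=\rho_\F(\xi,\d)$.

The case $\xi=\d$ is trivial.
Otherwise $l>k$, and hence $\rho_\F(\xi,\b)=l$.
The sets $F_{l-1}(\d)\cup\set\d$ and $F_{l-1}(\b)\cup\set\b$ have the same least element $\xi'$ above $\xi$.
It satisfies $\xi'\in(\g,\d]$ and $\rho_\F(\xi',\d)<l$.
Writing $v=h(l,\abs{F_l(\xi)})$, we get
$$g(\xi,\b)=v\,g(\xi',\b)=v\,g(\xi',\d)\,g(\d,\b)=g(\xi,\d)\,g(\d,\b).$$
This completes the induction.
\end{proof}

\begin{theorem}\label{t:cohen}
After adding one Cohen real there is a full coherent function with values in $\Gamma$.
\end{theorem}
\begin{proof}
Let $\F$ be a finite matrix in the ground model, and view the Cohen real as a function $h:\o\times\o\to\Gamma$ added by finite conditions.
We show that $g=g_{\F,h}$ is full.

Fix $v_0,\dots,v_{l-1}$, a name for a family as in the definition, and a condition.
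The poset is countable, so a stronger condition $p$ forces that the family contains an uncountable family $\ca$ from the ground model.
Take $N$ with $\operatorname{dom}(p)\sst N\times\o$.
Choose $b\in\ca$ lying above infinitely many members of $\ca$, and let $\b=\min b$.
One of these members, say $a$, misses the finite set $F_N(\b)$.

Extend $p$ by deciding, for $k=1,2,\dots$ in turn, the values $h(k,i)$ with $i<\abs{F_k(\b)}$, and stop when $a\sst F_k(\b)$.
Before step $k$, the values $g(\a',\b)$ for $\a'\in F_{k-1}(\b)\cup\set\b$ are already determined.
Consider the ordinals $\a\in a$ with $\rho_\F(\a,\b)=k$.
If there are any, then $k>N$, and the numbers $\abs{F_k(\a)}=\abs{F_k(\b)\cap\a}$ are distinct.
So by (\ref{eq:g}) we can give each such $g(\a,\b)$ any value we like.
We obtain a condition forcing $g(a(i),\b)=v_i$ for all $i<l$.
\end{proof}

\begin{theorem}\label{t:fca}
Under $\FCA$ there is a full coherent function with values in $\Gamma$.
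\end{theorem}
\begin{proof}
Enumerate $\Gamma=\set{u_j:j<\o}$.
We choose the type and the function $h$ together.
At step $k\ge1$, let $V_k$ be the finite set of all products of fewer than $k$ values $h(j,i)$, where $1\le j<k$ and $i<m_j$.
The empty product is included.
Let
$$W_k=\set{u_jw^{-1}:j<k,\ w\in V_k},$$
and choose $n_k>\max\{k,\abs{W_k}^{d_k}\}$.
Define $h(k,\cdot)$ so that every function from $d_k$ to $W_k$ has the form $c\mapsto h(k,r_k+id_k+c)$ for some $i<n_k-1$.
All other values of $h$ are arbitrary.
Let $\F$ be the matrix of a fully capturing scheme $\cs$ of this type, and let $g=g_{\F,h}$.

Let $\ca$ and $v_0,\dots,v_{l-1}$ be as in the definition of fullness.
Take $S\in\cs_k$ capturing members $a_0,\dots,a_{n_k-1}$ of $\ca$, where $k$ is so large that $v_0,\dots,v_{l-1}$ are among $u_0,\dots,u_{k-1}$.
The sets $a_i$ are disjoint, so they miss the root of $S$.
Let $b=a_{n_k-1}$ and $\b=\min b$.
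Let $\g$ be the first element of the last block of $S$.
Then $w=g(\g,\b)$ belongs to $V_k$, because $\rho_\F(\g,\b)<k$.

If $\a$ is the $c$th element of the $i$th block and $i<n_k-1$, then $\rho_\F(\a,\b)=k$, and (\ref{eq:g}) reads
$$g(\a,\b)=h(k,r_k+id_k+c)\,w.$$
The position of $a_i(j)$ in its block does not depend on $i$, and $v_jw^{-1}\in W_k$.
Hence there is $i<n_k-1$ such that $g(a_i(j),\b)=v_j$ for all $j<l$.
\end{proof}

\section{Lindel\"ofness and fullness}\label{s:lindelof}

Throughout this section, $g$ is a coherent function with values in $\Gamma$, and $\Gamma$ acts by linear isometries on a separable Banach space $Y$.
Let $E(g,Y)$ be the set of all countably supported functions $x:\o_1\to Y$ such that
\begin{equation}\label{eq:cont}
\lim_{\xi\to\d}\norm{x(\xi)-g(\xi,\d)x(\d)}=0\quad\mbox{for every limit }\d<\o_1.
\end{equation}
For such $x$, the function $\xi\mapsto\norm{x(\xi)}$ is continuous and has compact support, so it is bounded.
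Condition (\ref{eq:cont}) is preserved by uniform limits.
Hence $E=E(g,Y)$ is a Banach space with the supremum norm.

Let $E_\b$ be the subspace of functions vanishing above $\b$, so that $E=\bigcup_{\b<\o_1}E_\b$.
For $x\in E$, let $x|_\b\in E_\b$ be the function which agrees with $x$ on $\b+1$.
For $y\in Y$, let $z_{\b,y}(\xi)=g(\xi,\b)y$ when $\xi\le\b$, and $z_{\b,y}(\xi)=0$ when $\xi>\b$.

\begin{lemma}\label{l:local}
Each $E_\b$ is separable and contains $z_{\b,y}$ for all $y\in Y$.
For every $\varphi\in E^*$ there are $\b<\o_1$ and $\varphi_\a\in Y^*$, for $\a\le\b$, such that $\sum_\a\norm{\varphi_\a}<\infty$ and $\varphi(x)=\sum_{\a\le\b}\varphi_\a(x(\a))$.
Consequently, on bounded subsets of $E$ the weak topology is that of coordinatewise weak convergence.
\end{lemma}
\begin{proof}
For $x:\b+1\to Y$ put $\hat x(\xi)=g(\xi,\b)^{-1}x(\xi)$.
If $\d\le\b$ is a limit ordinal, coherence gives
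$$\norm{\hat x(\xi)-\hat x(\d)}=\norm{x(\xi)-g(\xi,\d)x(\d)}$$
for all large enough $\xi<\d$.
So $x\mapsto\hat x$ is an isometry of $E_\b$ onto the separable space $C(\b+1,Y)$.
The functions $z_{\b,y}$ correspond to constants.

Let $\varphi\in E^*$.
There is $\b$ such that $\varphi(x)=0$ whenever $x|_\b=0$.
Otherwise there would be uncountably many disjointly supported unit vectors on which $\varphi$ is positive.
Their finite sums have norm one, so $\varphi$ would be unbounded.
Thus $\varphi(x)=\varphi(x|_\b)$ for all $x$.
Since $\b+1$ is a countable compact space, the dual of $C(\b+1,Y)$ is $\ell_1(\b+1,Y^*)$, and the representation follows.
The series converges uniformly on bounded sets, which gives the last statement.
\end{proof}

\begin{theorem}\label{t:lindelof}
Suppose that $g$ is full.
Then $E(g,Y)$ is weakly Lindel\"of if and only if $0$ is in the weak closure of the orbit $\Gamma y$ for every $y\in Y$.
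\end{theorem}
\begin{proof}
Assume the condition on orbits, and suppose that $\cu$ is a weakly open cover of $E$ with no countable subcover.
By Lemma \ref{l:local}, there is an increasing sequence of countable families $\cu_\b\sst\cu$ such that $\cu_\b$ covers $E_\b$.
Pick $x_\b\in E\setminus\bigcup\cu_\b$, and $U_\b\in\cu_\b$ containing $x_\b|_\b$.
We will reach a contradiction by finding $\d<\b$ with $x_\b\in U_\d$.

Take $M$ and a stationary set $\Sigma$ of limit ordinals such that $\norm{x_\d}\le M$ for $\d\in\Sigma$.
Fix $\d\in\Sigma$.
By Lemma \ref{l:local}, there are a finite set $a_\d\sst\o_1$ containing $\d$, a finite set $\Psi_\d\sst B_{Y^*}$, and a rational $\e_\d>0$ such that $U_\d$ contains every $x$ with $\norm x\le M$ and
\begin{equation}\label{eq:nbhd}
\bigl\vert\varphi\bigl(x(\a)-x_\d|_\d(\a)\bigr)\bigr\vert<3\e_\d\quad\mbox{for all }\a\in a_\d\mbox{ and }\varphi\in\Psi_\d.
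\end{equation}
Put $y_\d=x_\d(\d)$.
By the assumption on orbits, there is $v_\d\in\Gamma$ such that $\abs{\varphi(v_\d y_\d)}<\e_\d$ for all $\varphi\in\Psi_\d$.
By (\ref{eq:cont}), there is $\g_\d<\d$ such that
$$\norm{x_\d(\xi)-g(\xi,\d)y_\d}<\e_\d\quad\mbox{whenever }\g_\d<\xi<\d.$$

Recall that $\Gamma$ is countable and $Y$ is separable.
So, by the pressing down lemma, there is an uncountable $\Sigma'\sst\Sigma$ such that:
\begin{enumerate}
\item $\e_\d=\e$, $v_\d=v$, $\g_\d=\g$, and $a_\d\cap\d=r$ do not depend on $\d\in\Sigma'$,
\item $\norm{y_\d-y_\b}<\e$ and $\norm{x_\d(\a)-x_\b(\a)}<\e$ for all $\d,\b\in\Sigma'$ and $\a\in r$,
\item the sets $a_\d\setminus\d$, for $\d\in\Sigma'$, are pairwise disjoint and of the same size.
\end{enumerate}
Note that $\min(a_\d\setminus\d)=\d$.
Apply fullness to the family in (3) and the values $1,v,\dots,v$.
We get $\d,\b\in\Sigma'$ such that $a_\d\sst\b$, $g(\d,\b)=1$, and $g(\a,\b)=v$ for all $\a\in a_\d$ above $\d$.

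We check (\ref{eq:nbhd}) for $x=x_\b$.
For $\a\in r$ it follows from (2).
If $\a\in a_\d\setminus\d$, then $\g<\a<\b$, and so
$$\norm{x_\b(\a)-g(\a,\b)y_\d}<2\e.$$
For $\a=\d$ this says that $\norm{x_\b(\d)-x_\d(\d)}<2\e$.
For $\a>\d$ we have $x_\d|_\d(\a)=0$, while $\abs{\varphi(x_\b(\a))}<\abs{\varphi(vy_\d)}+2\e<3\e$ for $\varphi\in\Psi_\d$.
Hence $x_\b\in U_\d\in\cu_\b$, contrary to the choice of $x_\b$.

For the other direction, suppose that $0$ is not in the weak closure of $\Gamma y$.
Take a finite $\Psi\sst Y^*$ with $\max_{\varphi\in\Psi}\abs{\varphi(vy)}\ge1$ for all $v\in\Gamma$.
The sets
$$H_\a=\set{x\in E:\max\nolimits_{\varphi\in\Psi}\abs{\varphi(x(\a))}\ge1}$$
are weakly closed, and $z_{\b,y}\in H_\a$ for all $\a\le\b$.
Their intersection is empty, because supports are countable.
So $E$ is not weakly Lindel\"of.
\end{proof}

The tightness of the dual ball is sensitive to orbits of finite tuples, rather than of single vectors.

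\begin{theorem}\label{t:tight}
Suppose that there are $y_0,\dots,y_n\in Y$, $\varphi\in B_{Y^*}$, and $c>0$ such that $\max_{i\le n}\abs{\varphi(vy_i)}\ge c$ for all $v\in\Gamma$.
Then the dual ball of $E(g,Y)$ is not countably tight.
\end{theorem}
\begin{proof}
Define $e_\a\in B_{E^*}$ by $e_\a(x)=\varphi(x(\a))$.
Supports are countable, so $0$ is in the closure of $\set{e_\a:\a<\o_1}$.
On the other hand, $\max_{i\le n}\abs{e_\a(z_{\b,y_i})}\ge c$ for all $\a\le\b$.
Hence $0$ is not in the closure of $\set{e_\a:\a\le\b}$ for any $\b<\o_1$.
\end{proof}

\section{Spheres}\label{s:spheres}

We now describe an action to which both Theorem \ref{t:lindelof} and Theorem \ref{t:tight} apply.
Fix $n\ge1$, and let $\mathbb S^n$ be the Euclidean unit sphere in $\mathbb R^{n+1}$.
Let $Y$ be the space of all odd continuous functions $y:\mathbb S^n\to\mathbb R$, with the supremum norm.
The countable group $\Gamma=GL_{n+1}(\mathbb Q)$ acts on $Y$ by the linear isometries
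$$(Ay)(p)=y\left(\frac{A^{-1}p}{\abs{A^{-1}p}}\right).$$
We give $Y^n$ the maximum norm and the diagonal action.

\begin{lemma}\label{l:orbit}
The weak closure of every orbit in $Y^n$ contains $0$.
\end{lemma}
\begin{proof}
An element $y$ of $Y^n$ is an odd continuous map from $\mathbb S^n$ to $\mathbb R^n$.
By the Borsuk--Ulam theorem, there is $q\in\mathbb S^n$ with $y(q)=y(-q)=0$.

Finitely many functionals on $Y^n$ are represented by finitely many signed measures on $\mathbb S^n$.
Let $\nu$ be the sum of their variations.
For each $p\in\mathbb S^n$, the linear forms on $\mathbb R^{n+1}$ which vanish at $p$ make up a Lebesgue null set.
So, by Fubini's theorem, there is a linear form $\ell$ such that $\ell(p)\ne0$ for $\nu$-almost every $p$.
Choose $A_j\in\Gamma$ converging to the linear map $p\mapsto\ell(p)q$.
If $\ell(p)\neq0$, then $A_jp/\abs{A_jp}$ converges to $q$ or to $-q$.
Hence $A_j^{-1}y$ converges to $0$ boundedly and $\nu$-almost everywhere.
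By dominated convergence, all the given functionals tend to $0$ along this sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
By Theorem \ref{t:cohen} or Theorem \ref{t:fca}, there is a full coherent function $g$ with values in $\Gamma$.
Let $E=E(g,Y)$.
Then $E^n=E(g,Y^n)$ is weakly Lindel\"of by Lemma \ref{l:orbit} and Theorem \ref{t:lindelof}.

Let $y_0,\dots,y_n\in Y$ be the coordinate functions, and let $\varphi$ be the evaluation at some point of $\mathbb S^n$.
Then $\sum_{i\le n}\varphi(Ay_i)^2=1$ for every $A\in\Gamma$.
So $B_{E^*}$ is not countably tight by Theorem \ref{t:tight}.
Finally, if $X$ is $E$ with the weak topology, then $X^n$ is Lindel\"of and $B_{E^*}$ is a compact subspace of $C_p(X)$.
\end{proof}

\begin{remark}
The dual ball of this space does have the convex version of the Fr\'echet property, known as Efremov's property.
That is, every point $\varphi$ in the closure of a convex set $A\sst B_{E^*}$ is the limit of a sequence from $A$.
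Indeed, $E$ is weakly Lindel\"of, so it has (C).
By Pol's theorem quoted in the introduction, $\varphi$ is in the closed convex hull of a countable set $A_0\sst A$.
By Lemma \ref{l:local}, all members of $A_0$ factor through a single map $x\mapsto x|_\b$.
As $E_\b$ is separable, the closed convex hull of $A_0$ is metrizable.
\end{remark}

\section{Measures}\label{s:measures}

In this section we prove Theorem \ref{t:B}.
The space $K$ will be glued from finite-dimensional sets along a scheme.
In each gluing we force two long averages to be close at every point, and this gives property (C).
At the same time we preserve certain measures which are told apart by variance, a continuous but nonlinear function on $P(K)$.

Let $I=[-1,1]$, and give finite powers of $I$ the supremum norm.
A map $\Phi:I^m\to I^m$ is \emph{triangular} if $\Phi(t)\rest j$ depends only on $t\rest j$, for every $j\le m$.
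For $j\le m$, a \emph{$j$-random vector} in $I^m$ is a random vector whose first $j$ coordinates are independent and uniformly distributed on $\set{-1,1}$, and whose other coordinates are constants.
Expectation is denoted by $\Ex$.

\subsection{The finite construction}
The next lemma corrects every vector to one with balanced averages, while hardly disturbing a random initial segment.

\begin{lemma}\label{l:balance}
Let $d\ge1$ and $\e>0$.
For arbitrarily large even $n$ there is a triangular Lipschitz map $Q=(Q_0,\dots,Q_{n-1})$ from $I^{nd}$ to $(I^d)^n=I^{nd}$ such that:
\begin{enumerate}
\item for every $t\in I^{nd}$ and every $1$-Lipschitz $f:I^d\to\mathbb R$,
$$\Bigl\vert\frac2n\sum_{i<n/2}f(Q_i(t))-\frac2n\sum_{n/2\le i<n}f(Q_i(t))\Bigr\vert\le\e;$$
\item for every $j\le nd$ and every $j$-random vector $t$, there is a $j$-random vector $t'$ with $t'\rest j=t\rest j$ and $\Ex\norm{Q(t)-t'}\le\e$.
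\end{enumerate}
\end{lemma}
\begin{proof}
Fix an even integer $q\ge10/\e$.
Let $N$ be a large multiple of $2^d$, and let $n=qN$.
By a \emph{row} we mean a sequence of $N$ \emph{entries} from $I^d$.
We write $t\in I^{nd}$ as a sequence of rows $t^0,\dots,t^{q-1}$.
For rows $u$ and $w$ put
$$D(u,w)=\sup_f\Bigl\vert\frac1N\sum_{i<N}\bigl(f(u_i)-f(w_i)\bigr)\Bigr\vert,$$
where $f$ ranges over $1$-Lipschitz functions on $I^d$ with $f(0)=0$.
Then $D$ is a pseudometric and $D(u,w)\le\norm{u-w}\le2$.
Let $e$ be a row which runs cyclically through $\set{-1,1}^d$.

Given $t$, define numbers $s_p$ and rows $y^p$ by
$$s_0=0,\qquad y^p=(1-s_p)t^p+s_pe,\qquad s_{p+1}=\min\Bigl\{1,\ q\max_{l\le p}D(y^l,e)\Bigr\}.$$
Set $Q(t)=(y^0,\dots,y^{q-1})$.
This map is Lipschitz.
It is triangular because $s_p$ depends only on the rows before $t^p$.

We prove (1).
If $D(y^p,e)\ge1/q$, then $y^l=e$ for all $l>p$.
So this happens for at most one $p$.
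Each half of $Q(t)$ consists of $q/2$ rows.
Hence the average of $f$ over either half differs from its average over $e$ by at most $1/q+4/q$.
The two averages therefore differ by at most $10/q\le\e$.

Now we prove (2).
Let $\tilde t$ be the constant vector which agrees with $(e,\dots,e)$ on the first $j$ coordinates, and with $t$ on the others.
Let $\tilde s_p$ and $\tilde y^p$ be computed from $\tilde t$, and put
$$\theta=\sum_{p<q}D(t^p,\tilde t^p),\qquad\Delta_p=\abs{s_p-\tilde s_p}.$$
If row $p$ contains one of the first $j$ coordinates, then all earlier rows of $\tilde t$ equal $e$.
In that case $\tilde s_p=0$, $\tilde y^p=\tilde t^p$, and $\norm{y^p-t^p}\le2\Delta_p$.
If it contains none, then $t^p=\tilde t^p$ and $\norm{y^p-\tilde y^p}\le2\Delta_p$.
In both cases $D(y^p,\tilde y^p)\le\theta+2\Delta_p$.
It follows that
$$\Delta_{p+1}\le q\max_{l\le p}(\theta+2\Delta_l),$$
and so $\Delta_p\le(3q)^p\theta$ by induction.

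Let $t'$ agree with $t$ on the first $j$ coordinates, and with $Q(\tilde t)$ on the others.
This is a $j$-random vector.
Consider a coordinate $c$ in row $p$.
If $c<j$, then $\tilde s_p=0$, and if $c\ge j$, then $t(c)=\tilde t(c)$.
In either case $\abs{Q(t)(c)-t'(c)}\le2\Delta_p$.
Thus $\norm{Q(t)-t'}\le2(3q)^q\theta$.

It remains to estimate $\Ex\theta$.
Fix $p$, and suppose that exactly $a$ entries of row $p$ lie entirely within the first $j$ coordinates.
Apart from these, $t^p$ and $\tilde t^p$ differ in at most one entry.
Let $v\in\set{-1,1}^d$.
The number of occurrences of $v$ among the first $a$ entries of $t^p$ has mean $a2^{-d}$ and variance at most $N$.
The corresponding number for $\tilde t^p$ is within $1$ of $a2^{-d}$.
All functions $f$ in the definition of $D$ satisfy $\abs f\le1$, so
$$\Ex D(t^p,\tilde t^p)\le\frac{2^d(\sqrt N+1)+2}N.$$
This bound does not depend on $j$ or $t$.
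Hence (2) holds for all large enough $N$.
\end{proof}

We now choose a type, together with triangular Lipschitz maps $\Phi_k:I^{m_k}\to I^{m_k}$.
For $x\in I^{m_k}$ and $i<n_k$, let $x^{[i]}\in I^{m_{k-1}}$ be the restriction of $x$ to the $i$th piece of the set $m_k$.

Let $\Phi_0$ be the identity on $I$.
Suppose that $\Phi_{k-1}$ is defined, and let $L_{k-1}\ge1$ be a Lipschitz constant for it.
Apply Lemma \ref{l:balance} with $d=d_k$ and $\e=2^{-k}/(8L_{k-1})$ to get $n_k>k$ and a map $Q^k$.
For $u\in I^{r_k}$ and $w\in I^{n_kd_k}$, define $\Phi_k(u^\frown w)$ by
\begin{equation}\label{eq:Phi}
\Phi_k(u^\frown w)^{[i]}=\Phi_{k-1}\bigl(u^\frown Q^k_i(w)\bigr)\quad\mbox{for all }i<n_k.
\end{equation}
These requirements agree on the root, because $\Phi_{k-1}$ is triangular.
The map $\Phi_k$ is again Lipschitz and triangular, since both $\Phi_{k-1}$ and $Q^k$ are.

\begin{lemma}\label{l:variance}
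Let $t$ be a $j$-random vector in $I^{m_k}$, and let $c<m_k$.
Then the variance of $\Phi_k(t)(c)$ is at least $1/2$ if $c<j$, and at most $1/4$ if $c\ge j$.
\end{lemma}
\begin{proof}
We show by induction on $k$ that
\begin{equation}\label{eq:close}
\Ex\abs{\Phi_k(t)(c)-\zeta}\le(1-2^{-k})/8,
\end{equation}
where $\zeta=t(c)$ if $c<j$, and $\zeta$ is some constant from $I$ if $c\ge j$.
This is clear for $k=0$.

Let $k\ge1$, and write $t=u^\frown w$ as in (\ref{eq:Phi}).
The vector $w$ is $\max\set{0,j-r_k}$-random.
Let $w'$ be given for it by Lemma \ref{l:balance}(2), and put $t'=u^\frown w'$.
Then $t'$ is $j$-random and $t'\rest j=t\rest j$.
Choose $i$ such that $c$ is in the $i$th piece of $m_k$.
By (\ref{eq:Phi}) and the choice of $Q^k$,
$$\Ex\bigl\lVert\Phi_k(t)^{[i]}-\Phi_{k-1}\bigl((t')^{[i]}\bigr)\bigr\rVert\le2^{-k}/8.$$
The vector $(t')^{[i]}$ is $j'$-random, where $j'$ is the number of elements of the $i$th piece below $j$.
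Applying the inductive hypothesis to it gives (\ref{eq:close}).

Write $Z=\Phi_k(t)(c)$.
If $c\ge j$, the variance of $Z$ is at most $\Ex(Z-\zeta)^2\le2\Ex\abs{Z-\zeta}\le1/4$.
If $c<j$, then $\zeta^2=1$ and $\Ex\zeta=0$.
Hence $\Ex Z^2\ge1-2\Ex\abs{Z-\zeta}\ge3/4$ and $\abs{\Ex Z}\le1/8$, so the variance is at least $1/2$.
\end{proof}

\subsection{The compact space}
Let $\cs$ be a scheme of the type just chosen.
For $S\in\cs_k$, identify $I^S$ with $I^{m_k}$ by the increasing enumeration, and set
$$K_S=\set{x\in I^{\o_1}:x\rest S\in\Phi_k[I^{m_k}]},\qquad K(\cs)=\bigcap_{S\in\cs}K_S.$$
Each $K_S$ is compact and non-empty.
By (\ref{eq:Phi}), we have $K_S\sst K_{S_i}$ for every piece $S_i$ of $S$.
So, by Lemma \ref{l:schemematrix} and induction, $K_S\sst K_T$ whenever $T\sst S$ are in $\cs$.
Note also that $\cs$ is directed by inclusion.

\begin{theorem}\label{t:PK}
The space $P(K(\cs))$ is not countably tight.
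\end{theorem}
\begin{proof}
For $\b<\o_1$, the variance
$$V_\b(\nu)=\int x(\b)^2\,d\nu(x)-\Bigl(\int x(\b)\,d\nu(x)\Bigr)^2$$
is a continuous function of $\nu\in P(I^{\o_1})$.

Fix $\a<\o_1$.
For $S\in\cs_k$, take any $\abs{S\cap\a}$-random vector $t$ in $I^{m_k}$.
Let $\nu_{\a,S}$ be the distribution of the random point which equals $\Phi_k(t)$ on $S$ and $0$ elsewhere.
Then $\nu_{\a,S}(K_T)=1$ for all $T\sst S$ in $\cs$.
Let $\nu_\a$ be a cluster point of the net $\seq{\nu_{\a,S}:S\in\cs}$ in the compact space $P(I^{\o_1})$.
Each $K_T$ is closed, so $\nu_\a(K_T)=1$.
Hence the support of $\nu_\a$ is contained in every $K_T$, that is, $\nu_\a\in P(K(\cs))$.
By Lemma \ref{l:variance} and continuity,
$$V_\b(\nu_\a)\ge1/2\ \mbox{ for }\b<\a,\qquad V_\b(\nu_\a)\le1/4\ \mbox{ for }\b\ge\a.$$

Let $\mu$ be a cluster point of the net $\seq{\nu_\a:\a<\o_1}$.
Then $V_\b(\mu)\ge1/2$ for all $\b$.
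So $\mu$ is in the closure of $\set{\nu_\a:\a<\o_1}$, but it is not in the closure of $\set{\nu_\a:\a\le\b}$ for any $\b<\o_1$.
\end{proof}

\begin{theorem}\label{t:CK}
If $\cs$ is fully capturing, then $C(K(\cs))$ has property (C).
\end{theorem}
\begin{proof}
Write $K=K(\cs)$.
The density of $C(K)$ is at most $\aleph_1$, so we may use Lemma \ref{l:C}.
Let $\seq{f_\xi:\xi<\o_1}$ be a sequence in $C(K)$, and let $\e>0$.

By the Stone--Weierstrass theorem, there are finite sets $a_\xi\sst\o_1$ and polynomials $p_\xi$ with rational coefficients such that
$$\abs{f_\xi(x)-p_\xi(x\rest a_\xi)}\le\e/3\quad\mbox{for all }x\in K,$$
where the variables are listed in increasing order.
Adding a dummy variable, assume that $\xi\in a_\xi$.
There is an uncountable set $\Sigma\sst\o_1$ on which $\abs{a_\xi}=l$, the polynomial $p_\xi=p$, and the position of $\xi$ in $a_\xi$ are all constant.
In particular, the sets $a_\xi$ for $\xi\in\Sigma$ are distinct.
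Let $\Lambda\ge1$ be a Lipschitz constant for $p$ on $I^l$.

Take $k$ with $\Lambda2^{-k}<\e/3$, and $S\in\cs_k$ capturing sets $a_{\xi_0},\dots,a_{\xi_{n-1}}$, where $n=n_k$ and $\xi_i\in\Sigma$.
The ordinals $\xi_i$ are distinct and occupy the same position in the respective pieces $S_i$.
So $\xi_i$ lies in the $i$th block, and $\xi_0<\dots<\xi_{n-1}$.
Let $\pi:I^{m_{k-1}}\to I^l$ be the projection onto the positions which $a_{\xi_i}$ occupies in $S_i$.
It does not depend on $i$.

Let $x\in K$.
Then $x\rest S=\Phi_k(u^\frown w)$ for some $u$ and $w$.
Define $f:I^{d_k}\to\mathbb R$ by
$$f(y)=p\bigl(\pi(\Phi_{k-1}(u^\frown y))\bigr).$$
This function is $\Lambda L_{k-1}$-Lipschitz, and $p(x\rest a_{\xi_i})=f(Q^k_i(w))$ by (\ref{eq:Phi}).
By Lemma \ref{l:balance}(1) and the choice of $Q^k$, the averages of these numbers over $i<n/2$ and over $i\ge n/2$ differ by at most $\Lambda2^{-k}$.
As $x$ was arbitrary,
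$$\Bigl\lVert\frac2n\sum_{i<n/2}f_{\xi_i}-\frac2n\sum_{n/2\le i<n}f_{\xi_i}\Bigr\rVert\le\frac{2\e}3+\Lambda2^{-k}<\e.$$
This is the hypothesis of Lemma \ref{l:C}.
\end{proof}

Theorem \ref{t:B} follows from Theorem \ref{t:PK} and Theorem \ref{t:CK}.
Combining our examples with the positive results quoted in the introduction, we obtain the following.

\begin{corollary}
Each of the following statements fails under $\diamondsuit$.
\begin{enumerate}
\item If $X$ is Lindel\"of, then every compact subspace of $C_p(X)$ is countably tight.
\item If a Banach space $E$ has property (C), then $B_{E^*}$ is countably tight.
\item If $K$ is compact and $C(K)$ has property (C), then $P(K)$ is countably tight.
\end{enumerate}
Statement (3) is independent of ZFC.
So are (1) and (2), provided that PFA is consistent.
\end{corollary}
\begin{proof}
The failures are given by Theorem \ref{t:A} and Theorem \ref{t:B}.
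Statements (1) and (2) follow from PFA by \cite{Ar92} and \cite{MP}, respectively.
Statement (3) follows from $\mathrm{MA}+\neg\mathrm{CH}$ by \cite{FPR}.
\end{proof}

We do not know whether CH alone refutes any of the three statements.
Our examples also leave open the question from \cite{MP} whether (2) follows from $\mathrm{MA}+\neg\mathrm{CH}$.

\end{document}
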